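\documentclass[a4paper,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{a4wide}
\allowdisplaybreaks

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\e}{\epsilon}
\renewcommand{\S}{\Sigma}
\newcommand{\n}{\nabla}
\renewcommand{\L}{\mathcal L}
\renewcommand{\d}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
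\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Generic vacuum data create no closed causal curves]
{Generic vacuum initial data do not create\\ closed causal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a chronology protection theorem for the Einstein vacuum equations in dimension at least four. Initial data are said to create a closed causal curve if, in some smooth vacuum spacetime, the curve lies on their Cauchy horizon and the rest of the closure of its local past lies in their domain of dependence. We show that such data form a meagre set among asymptotically flat data, among data on a bounded region, and among data without Killing fields on a closed manifold. The horizon need not be compact or differentiable, and no symmetry, analyticity or non-degeneracy is assumed. In particular, the vacuum cores of Ori's time machines are non-linearly unstable in the smooth category. The proof has two parts. We first construct infinitely many singular gravitational waves which are completely absorbed by the closed curve. We then show that they impose infinitely many conditions on the initial data for the non-linear equations.
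\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the strong cosmic censorship conjecture of Penrose \cite{Penrose}, the Einstein vacuum equations are deterministic for generic initial data. The most drastic way for determinism to fail is that a closed causal curve forms out of causally well-behaved data, as in the Taub--NUT spacetime. Whether this can happen in a stable way is the classical part of Hawking's chronology protection problem \cite{Hawking}.

For \emph{compact} Cauchy horizons the problem has been approached through symmetry. Moncrief and Isenberg \cite{MI} found that an analytic compact horizon with closed generators forces the existence of a Killing field. For non-degenerate horizons, analyticity was removed by Friedrich, R\'acz and Wald \cite{FRW}. Petersen and R\'acz \cite{PR}, using \cite{P18}, removed the assumption on the generators as well. The normalisation of the surface gravity which they require is provided by \cite{RB,GM}; see also \cite{P19,HM}. Since Killing fields are exceptional \cite{BCS}, so are these horizons.

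A closed causal curve can also appear on a non-compact horizon, and this is the relevant case for isolated systems. Ori \cite{Ori05,Ori07} constructed time machines in which a closed null geodesic forms from the data on a vacuum solid torus. The first of them is
\begin{equation}\label{eq: Ori}
	g = 2\,dv\,dy + \big(2\kappa y + H(v,x)\big)\,dv^2 + |dx|^2, \qquad v \in \R/\mathbb Z,
\end{equation}
where $\kappa>0$ and $H$ is harmonic in $x$. No symmetry theorem can hold in this setting. Indeed, for general $H$ the local Killing fields of \eqref{eq: Ori} are the multiples of $e^{-\kappa v}\d_y$ (see \cite{EK}), and these are not periodic. Ori singled out stability as the main open question. He pointed out that a classical instability had not been established, in particular for horizons which are not compactly generated and beyond geometric optics. The arguments in the literature concern test particles, test fields and quantum fields \cite{Hawking,Rendall,KRW,Krasnikov}, and in some non-vacuum models defocusing is known to compensate for the blue shift \cite{MTY,FrMo}. Non-linear instability without symmetry has recently been proved for the Cauchy horizon of Kerr \cite{Gurriaran,LS,OpenAI}, but those proofs use closeness to the Kerr geometry.

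In this paper we show, for the full vacuum equations and with no reference to a model solution, that a closed causal curve is generically not the first thing to go wrong. The proof rests on two observations.

The first is linear. The past of the closed curve turns out to be bounded by a \emph{smooth} null hypersurface, and there are infinitely many solutions of the linearised Einstein equations which are singular along this hypersurface and vanish to its future. These waves run into the closed curve and disappear. A scalar model, for \eqref{eq: Ori} with $H=0$ and $x \in \R^{n-1}$, is
\[
	e^{2\pi i k v}\big(y-\tfrac\kappa2|x|^2\big)_+^{z}, \qquad z=-\tfrac{n-1}2+\tfrac{2\pi i k}{\kappa}, \quad k \neq 0.
\]
A linear perturbation which stays smooth up to the closed curve has vanishing symplectic product with each such wave. These conditions take the place of the Killing field.

The second observation carries this over to the non-linear equations. Two vacuum spacetimes with bounded curvature derivatives can separate only at a polynomial rate as the closed curve is approached. If they are $\e$-close initially, interpolation makes them $\e^{3/4}$-close all the way up to the curve. The quadratic terms in the Einstein equations are then $o(\e)$, so the linear conditions survive.

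\smallskip

All manifolds and metrics below are smooth. Spacetimes are time-oriented, have signature $(-,+,\dots,+)$ and dimension $n+1\geq4$, and are called vacuum if $\Ric=0$. Fix a connected $n$-manifold $\S$. By \emph{vacuum data} we mean a solution $d=(\bar g,K)$ of the vacuum constraint equations on $\S$. A spacetime \emph{contains} $d$ if $\S$ is embedded in it as an acausal spacelike hypersurface with induced data $d$. The domain of dependence $D(\S)$ is then open and globally hyperbolic \cite[Lemma 14.43]{ONeill}. We write $I^\pm(\,\cdot\,;N)$ for chronological futures and pasts within an open set $N$.

\begin{definition}\label{def: create}
Let $(M,g)$ be a vacuum spacetime containing $d$. A closed causal curve $\gamma$ in $M$ is \textbf{created} by $\S$ if it has a neighbourhood $N$ with
\begin{equation}\label{eq: create}
	N\cap\overline{I^-(\gamma;N)} \subset D(\S)\cup\gamma.
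\end{equation}
The data $d$ \textbf{create a closed causal curve} if this happens in some vacuum spacetime containing $d$.
\end{definition}

\begin{remark}
If $\gamma\subset I^+(\S)$ is any closed generator of the future Cauchy horizon, then $I^-(\gamma;N)\subset D(\S)$ for small $N$. Condition \eqref{eq: create} adds only that the boundary of this set meets the horizon nowhere but in $\gamma$. In other words, $\gamma$ is not preceded by another breakdown of predictability. In the Appendix we verify \eqref{eq: create} for Ori's example \eqref{eq: Ori}, and for every future incomplete closed generator near which the horizon is smooth and totally geodesic. The latter case includes Taub--NUT and the core of \cite{Ori07}.
\end{remark}

Let $\Box=\n^a\n_a$, and let $(\Box_Lw)_{ab}=\Box w_{ab}+2R_{acbd}w^{cd}$ be the Lichnerowicz operator. Our first result makes the first observation precise.

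\begin{thm}[Absorbed gravitational waves]\label{thm: waves}
Let $\gamma$ be a closed causal curve created by $\S$. Then $\gamma$ is a future incomplete closed null geodesic. On a neighbourhood of $\gamma$ there is a smooth function $f$, with $df\neq0$, such that $\{f=0\}$ is a null hypersurface containing $\gamma$ and $\{f\geq0\}\subset D(\S)\cup\gamma$. On this neighbourhood there are distributions
\[
	w_k=f_+^{z_k}a_k, \qquad z_k=z_0+\frac{2\pi ik}\kappa, \qquad k\in\N_0,
\]
where $\kappa>0$ and $\operatorname{Im}z_0>0$, which satisfy
\[
	\Box_Lw_k=0,\qquad \div w_k=0,\qquad \tr w_k=0.
\]
The $a_k$ are smooth complex symmetric $2$-tensors. At one point of $\gamma$ they have a common value, whose restriction to $\ker df$ is non-zero.
\end{thm}

The second result says that the data which create closed causal curves have infinite codimension, in the following sense.

\begin{thm}[Infinitely many conditions on the data]\label{thm: codim}
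There is a countable family of sets $\cB_i$ of vacuum data, depending only on $\S$, with the following property. If $d$ creates a closed causal curve, then there are an index $i$ with $d\in\cB_i$, a compact set $\Omega\subset\S$, an integer $m$ and distributions $\ell_0,\ell_1,\dots$ supported in $\Omega$ such that:
\begin{enumerate}
\item[(a)] The $\ell_k$ span an infinite dimensional space of functionals on the smooth compactly supported solutions of the linearised constraint equations at $d$.
\item[(b)] For all $d'\in\cB_i$ sufficiently close to $d$ in $C^m(\Omega)$,
\[
	|\ell_k(d'-d)|\leq C_k\,\|d'-d\|_{C^m(\Omega)}^{3/2}.
\]
\end{enumerate}
\end{thm}

Now let $\cD$ be one of the following spaces of vacuum data.
\begin{enumerate}
\item[(i)] $\S$ is the union of a compact set and finitely many (at least one) Euclidean ends, $q\in(\frac{n-2}2,n-2)$ is fixed, and $\cD$ consists of the data with $\d^\alpha(\bar g-\delta)=O(|x|^{-q-|\alpha|})$ and $\d^\alpha K=O(|x|^{-q-1-|\alpha|})$ for all $\alpha$. The topology is given by the corresponding seminorms.
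\item[(ii)] $\S$ is the interior of a compact manifold with non-empty boundary, and $\cD$ consists of the data which are smooth up to the boundary, with the $C^\infty$ topology.
\item[(iii)] $\S$ is closed, and $\cD$ consists of the data whose development has no non-trivial Killing field, with the $C^\infty$ topology.
\end{enumerate}
Each of these is a Baire space. Our main result is the following.

\begin{thm}[Chronology protection]\label{thm: main}
The data which create a closed causal curve form a meagre subset of $\cD$.
\end{thm}

The same holds for the time reverse of Definition \ref{def: create}. Baire's theorem gives an answer to Ori's question in the smooth category.

\begin{cor}[Instability of time machines]\label{cor: Ori}
Every element of $\cD$ is a limit of data which create no closed causal curve. In particular, this holds for the data on the vacuum cores of the time machines of \cite{Ori05,Ori07}.
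\end{cor}

These results do not settle the classical chronology protection problem in full. They say nothing about closed generators which violate \eqref{eq: create}, or about horizons without closed generators, for which \cite{PR} covers the compact non-degenerate case. They also do not exclude spacetimes which have low regularity or are not vacuum beyond the horizon.

Several of our tools are adapted from other settings. Lemma \ref{le: kappa} uses a Lorentzian form of the volume growth argument of Calabi and Yau \cite{Yau}. The invariant manifold in Lemma \ref{le: cone} is obtained by Sternberg's method \cite{Sternberg}. Lemmas \ref{le: energy} and \ref{le: solve} are local versions of results of Petersen \cite{P18}. The waves $w_k$ resemble the dual resonant states of de Sitter space \cite{HX}. We compare two vacuum metrics by a wave equation for the curvature coupled to transport equations, as in \cite{Alexakis,IK}. The strategy of covering the exceptional data by countably many sets defined by curvature bounds, and then using Baire category, appears for data near Kerr in \cite{OpenAI}.

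Theorem \ref{thm: waves} is proved in Section \ref{sec: waves}, and Theorems \ref{thm: codim} and \ref{thm: main} in Section \ref{sec: generic}. The Appendix recalls the linearisation stability of the constraint equations and treats the examples.

\section{Existence of absorbed gravitational waves}\label{sec: waves}

In this section and the next, $(M,g)$ is a vacuum spacetime containing $d$, and $\gamma$ and $N$ are as in Definition \ref{def: create}. We put
\[
	D:=D(\S),\qquad P:=N\cap\overline{I^-(\gamma;N)}.
\]
A past directed causal curve in $N$ which starts in $P$ stays in $P$. Futures and pasts of subsets of $D$ are taken within $D$. Since $\S$ is acausal, no closed causal curve meets $D$. We fix a future directed timelike vector field $Z$ on $M$, and measure tensors with an auxiliary Riemannian metric. A smooth section is called \emph{flat} along a set if it vanishes there to infinite order.

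\subsection{The closed geodesic}

Every point of the open set $I^+(\gamma;N)\cap I^-(\gamma;N)$ lies on a closed causal curve. By \eqref{eq: create} this set is contained in $\gamma$, so it is empty. Hence no timelike curve in $N$ joins two points of $\gamma$. It follows \cite[Chap.~10]{ONeill} that $\gamma$ is an embedded closed null geodesic and that it has no conjugate points, however often it is traversed. We parametrise it by $v\in\R$, future directed and with minimal period $1$, so that
\begin{equation}\label{eq: kappa}
	\n_{\dot\gamma}\dot\gamma=-\kappa\dot\gamma
\end{equation}
for a constant $\kappa$. Then $\int e^{-\kappa v}dv$ is an affine parameter. Put $\beta:=e^{-\kappa}$.

\begin{lemma}\label{le: kappa}
We have $\kappa>0$. Thus $\gamma$ is future incomplete.
\end{lemma}

\begin{proof}
Suppose that $\kappa\leq0$. Let $\underline L$ be a periodic null vector field along $\gamma$ with $g(\underline L,\dot\gamma)=-1$. By the Gauss lemma and \eqref{eq: kappa}, the map $(v,y)\mapsto\exp_{\gamma(v)}(-y\underline L)$ pulls $g$ back to
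\[
	2\,dv\,dy+\big(2\kappa y+O(y^2)\big)\,dv^2.
\]
For small $\delta>0$, the curve $c$ given by $y=\delta/v$, $v\geq1$, therefore satisfies $g(\dot c,\dot c)\leq-\delta/v^2$. It is a future directed timelike curve of infinite length in $I^-(\gamma;N)\subset D$. We may assume that it lies in the interior of a compact neighbourhood $N'\subset N$ of $\gamma$. A past directed timelike curve starting on $c$ can leave $N'$ only through the compact set $P\cap\d N'\subset D$. With $p:=c(1)$, the set
\[
	X:=I^+(p)\cap I^-(c)\subset N'\cup\big(J^+(p)\cap J^-(P\cap\d N')\big)
\]
thus has finite volume.

Let $X_0:=I^+(p)\cap I^-(c(2))$, and let $l<\infty$ be the Lorentzian distance in $D$ from $p$ to $c(2)$. Given $T>0$, choose a point $q$ on $c$ at distance at least $T$ from $c(2)$. Along the past directed unit speed geodesics from $q$, up to their cut points, write the volume form as $j(s,\omega)\,ds\,d\omega$. By the Raychaudhuri equation, $j/s^n$ is non-increasing in $s$. If the point $(s,\omega)$ lies in $X_0$, then $s\geq T$, the preceding part of the geodesic lies in $X$, and
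\[
	j(s,\omega)\leq\frac{2^{n+1}}T\int_{s-T/2}^sj(s',\omega)\,ds'.
\]
For fixed $\omega$, these values of $s$ lie in an interval of length $l$. The cut locus has measure zero, so $\vol X_0\leq2^{n+1}l\,T^{-1}\vol X$. For large $T$ this is a contradiction.
\end{proof}

Consider the Jacobi fields along $\gamma$ which are orthogonal to $\dot\gamma$, modulo $\dot\gamma$. Let $E_k$ be the subspace of those which vanish at $v=k$.

\begin{lemma}\label{le: Green}
As $k\to\infty$, the spaces $E_k$ converge to a Lagrangian subspace $E$, invariant under the shift $v\mapsto v+1$, on which each evaluation map $J\mapsto J(v)\in\dot\gamma^\perp/\dot\gamma$ is an isomorphism. Every eigenvalue $\mu$ of the map $\sM:J(0)\mapsto J(1)$, $J\in E$, satisfies
\[
	|\mu|\leq\beta^{1/2}.
\]
\end{lemma}

\begin{proof}
The first statement is the usual construction of the stable Jacobi tensor \cite[Chap.~12]{BEE}. Since there are no conjugate points, $E_k$ is for $k>v$ the graph of a symmetric map $J(v)\mapsto J'(v)$. This map increases with $k$ and is bounded above by the corresponding map for $E_{v-1}$, so it converges. The limit is invariant since the shift takes $E_{k+1}$ to $E_k$.

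Let $A(v)$ be the map $J(0)\mapsto J(v)$ for $J\in E$, so that $A(v+1)=A(v)\sM$. Put
\[
	G(v):=\int_0^vA(s)^{-1}A(s)^{-T}e^{-\kappa s}\,ds.
\]
The Jacobi tensor which equals the identity at $v=0$ and vanishes at $v=k$ is $A(v)\big(1-G(v)G(k)^{-1}\big)$. Hence $E_k\to E$ implies $G(k)^{-1}\to0$, and so $\int_0^\infty|A^{-T}\xi|^2e^{-\kappa s}ds=\infty$ for every complex $\xi\neq0$. If $\sM^T\xi=\mu\xi$, this integral is a geometric series with ratio $\beta|\mu|^{-2}$. The ratio must therefore be at least $1$.
\end{proof}

\subsection{The past light cone of the closed geodesic}

\begin{lemma}\label{le: cone}
There is a smooth embedded null hypersurface $\cC\subset P$ containing $\gamma$, such that the linearised return map of its generators at $\gamma$ is $\sM$.
\end{lemma}

Equality can occur in Lemma \ref{le: Green}. In that case there is no spectral gap, so we cannot simply quote the strong stable manifold theorem.

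\begin{proof}
\emph{Step 1: The return map.} Let $\Gamma$ be a small timelike hypersurface through $\gamma(0)$, transverse to $\gamma$. Choose coordinates $(x,y)\in\R^{n-1}\times\R$ on $\Gamma$, centred at $\gamma(0)$, such that $\d_y$ is past directed timelike and $\d_{x^i}\perp\dot\gamma$ at the origin. A null geodesic close to $\gamma$ is described by the point $(x,y)$ where it meets $\Gamma$ and by the restriction to $\Gamma$ of its tangent covector, which we scale to be $dy-p\,dx$. Let $\Pi$ be the first return map in the coordinates $(x,y,p)$, and let $\alpha:=dy-p\,dx$. For a variation through null geodesics, the scalar product of the variation field with the tangent is constant. Together with \eqref{eq: kappa} this gives
\[
	\Pi^*\alpha=\lambda\,\alpha,\qquad\lambda(0)=\beta.
\]
The spaces $E_k$ and $E$ are Lagrangian subspaces of $\ker\alpha|_0$, and they are graphs of differentials of quadratic forms in $x$. After subtracting a quadratic form from $y$, we have $E=\{p=0\}$ and $E_k=\{p=dq_k(x)\}$ for $k\geq1$, where $q_k\to0$.

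By Lemma \ref{le: Green} there are a Euclidean norm on $\R^{n-1}$ and numbers $\sigma,\theta<1$ with $\|\sM\|<\sigma$ and $\sigma^3<\theta\beta$. Call a $C^2$ function $u$ on $\{|x|\leq\rho\}$ \emph{small} if $u(0)=0$, $du(0)=0$ and $|D^2u|\leq\eta_0$. Write $j^1u(x):=(x,u(x),du(x))$. The $x$-component of $\Pi^{-1}\circ j^1u$ is $C^1$-close to $\sM^{-1}$. So if $\eta_0$ and $\rho_0$ are small enough and $\rho\leq\rho_0$, each small $u$ determines a function $\cT u$ and a map $R_u$ on the same ball by
\[
	\Pi\circ j^1(\cT u)=j^1u\circ R_u.
\]
Moreover $|DR_u|\leq\sigma$, and $\sigma^3\leq\theta\lambda$ along $j^1(\cT u)$. Replace $u$ by $u+sq$ in this equation, differentiate in $s$ and apply $\alpha$. If $u$ and $u+q$ are small, this gives
\begin{equation}\label{eq: variation}
	\cT(u+q)(x)-\cT u(x)=\int_0^1\lambda^{-1}\,q\big(R_{u+sq}(x)\big)\,ds,
\end{equation}
where $\lambda$ is evaluated at $j^1\cT(u+sq)(x)$.

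\emph{Step 2: A smooth fixed point.} Since $E$ is invariant, $\cT0=O(|x|^3)$. If $u=O(|x|^3)$ is smooth and $q$ is a homogeneous polynomial of degree $j\geq3$, then \eqref{eq: variation} shows that
\[
	\cT(u+q)=\cT u+\beta^{-1}q\circ\sM+O(|x|^{j+1}).
\]
The map $q\mapsto q-\beta^{-1}q\circ\sM$ is invertible, because $\sigma^j<\beta$. We can thus solve $\cT u=u$ order by order. By Borel's lemma there is a smooth $u_0=O(|x|^3)$ such that $\cT u_0-u_0$ is flat at $0$.

Put $\iota:=j^1u_0$ and $R:=R_{u_0}$. Let $\Xi$ be a smooth map of $\R^{2n-1}$ to itself which has bounded derivatives and equals $\Pi^{-1}$ near $0$. Then $\Xi\circ\iota\circ R-\iota$ is flat at $0$. By the chain rule, $\|R^k\|_{C^j}\leq C_j\sigma^k$, and the derivatives of $\Xi^k$ of orders $1,\dots,j+1$ are bounded by $C_j^k$. The maps $\iota_k:=\Xi^k\circ\iota\circ R^k$ therefore satisfy
\[
	\|\iota_{k+1}-\iota_k\|_{C^j}\leq C_{j,l}\,C_j^k\,\sigma^{lk}\qquad\text{for every } l.
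\]
They converge in $C^\infty$ to a map $\iota_\infty=\Xi\circ\iota_\infty\circ R$ with the same Taylor series at $0$ as $\iota$. On a smaller ball, all $\iota_k$ take values in the set where $\Xi=\Pi^{-1}$. There, $\iota_{k+1}=\Xi\circ\iota_k\circ R$ gives $\iota_k^*\alpha=0$ by induction. So near $0$ the image of $\iota_\infty$ is that of $j^1u_\infty$, for a smooth $u_\infty=O(|x|^3)$ with $\cT u_\infty=u_\infty$.

We replace $y$ by $y-u_\infty(x)$ and decrease $\rho_0$, so that $\cT0=0$. The null geodesics with $y=p=0$ form an invariant Legendrian family. By Lemma \ref{le: Green}, its non-trivial Jacobi fields along $\gamma$ have no zeros. Near $\gamma$ the family therefore sweeps out an embedded null hypersurface $\cC$, with return map $R_0$ and $DR_0(0)=\sM$.

\emph{Step 3: The inclusion $\cC\subset P$.} Call a small function \emph{admissible} if its graph in $\Gamma$ lies in $P$. If $u$ is admissible, then so is every small function $u'\geq u$. So is every small function $u'\geq\cT u$, because each point of the graph of $\cT u$ is joined to the graph of $u$ by a future directed null geodesic in $N$.

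Choose $k_0$ with $|D^2q_k|\leq\eta_0/2$ for $k\geq k_0$. The function $\cT q_k$ has Taylor polynomial $q_{k+1}$ of order two. It depends smoothly on $q_k$, and $\cT0=0$. With \eqref{eq: variation} we obtain, for $b\geq0$ and as long as the argument is small,
\begin{equation}\label{eq: barrier}
	\cT\big(q_k+b|x|^3\big)\leq q_{k+1}+\big(\theta b+C|D^2q_k|\big)|x|^3,
\end{equation}
where $C$ is independent of $k$, $b$ and $\rho$. Follow the null geodesics which arrive at $\gamma(k_0)$, with direction close to $\dot\gamma$, backwards through $k_0$ periods. They meet $\Gamma$ in the graph of a function $q_{k_0}+O(|x|^3)$. Hence $q_{k_0}+b_{k_0}|x|^3$ is admissible near $0$ for some $b_{k_0}\geq0$. Define $b_{k+1}:=\theta b_k+C|D^2q_k|$. Then $b_k\to0$, so we can choose $\rho$ such that all the functions $q_k+b_k|x|^3$ are small and the first one is admissible. By \eqref{eq: barrier} they are all admissible. They converge to $0$ and $P$ is closed in $N$, so $0$ is admissible. Following the generators backwards, we get $\cC\subset P$ after shrinking $\cC$.
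\end{proof}

\subsection{The time function}

Let $f$ be a defining function of $\cC$ which is positive on the past side, and put $L:=\n f$. We scale $f$ so that $L=\dot\gamma$ on $\gamma$. By Lemma \ref{le: cone} we can restrict to a neighbourhood of $\gamma$ in which $\{f\geq0\}\subset P$. Since $\cC$ is null,
\begin{equation}\label{eq: eikonal}
	Lf=g(L,L)=-2\tilde\kappa f
\end{equation}
for a smooth function $\tilde\kappa$. Taking the gradient gives $\n_LL=-\tilde\kappa L$ on $\cC$, so $\tilde\kappa=\kappa$ on $\gamma$.

The Floquet multipliers of the closed orbit $\gamma$ of $L$ are $\beta^2$ and the eigenvalues of $\sM$. They all have modulus less than $1$. Near $\gamma$ there is thus a smooth Lyapunov function $r$, comparable to the squared distance from $\gamma$, with $Lr\leq-c_0r$ for some $c_0>0$. For small $\delta>0$ put
\[
	t:=f+\delta r,\qquad Q_s:=\{f\geq0,\ t\leq s\},\qquad B_s:=\{f\geq0,\ t=s\}.
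\]
For small $s$ the sets $Q_s$ are compact, and they shrink to $\gamma$ as $s\to0$.

\begin{lemma}\label{le: time}
There are $t_0,c>0$ such that on $Q_{2t_0}$ the vector field $\n t$ is non-zero and future directed, with
\begin{equation}\label{eq: time}
	g(\n t,\n t)\leq-ct,\qquad Lt\leq-ct,
\end{equation}
and such that $Q_{2t_0}\setminus\gamma\subset D\cap I^+(\S)$.
\end{lemma}

\begin{proof}
We have $|dr|^2\leq Cr$. On $\{f\geq0\}$ and near $\gamma$, equation \eqref{eq: eikonal} gives
\[
	g(\n t,\n t)\leq-\kappa f-2\delta c_0r+C\delta^2r,\qquad Lt\leq-\kappa f-\delta c_0r.
\]
This proves \eqref{eq: time} on some $Q_s$, and $\n t=\dot\gamma$ on $\gamma$. By \eqref{eq: create}, $Q_s\setminus\gamma\subset D$. The backward orbits of $L$ in $Q_s\setminus\gamma$ are causal and reach $B_s$, so $Q_s\setminus\gamma\subset J^+(B_s)$. The set $J^+(B_s)\cap J^-(\S)$ is a compact subset of $D$. It is therefore disjoint from $Q_{2t_0}$ for small $t_0$.
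\end{proof}

We write $Q:=Q_{t_0}$ and $B:=B_{t_0}$. The set $Q$ is a compact manifold with corners. Its future boundary lies in $\cC$, and its past boundary is the spacelike hypersurface $B$.

\subsection{The energy estimate}

The next lemma will be used in both time directions.

\begin{lemma}\label{le: energy}
Fix two vector bundles over $Q$ with connections and positive definite metrics, and a constant $C_0$. There are $\Lambda,C>0$ with the following property. Let $\phi$ and $\psi$ be smooth sections of these bundles, and assume that
\[
	|\Box\phi|^2+|\n_Z\psi|^2\leq C_0\,\mathcal E+\mathcal F,\qquad\mathcal E:=|\phi|^2+|\n\phi|^2+|\psi|^2,
\]
for a function $\mathcal F\geq0$.
\begin{enumerate}
\item[(a)] If $\phi$ and $\psi$ vanish near $B$, then $\int_Qt^\Lambda\mathcal E\leq C\int_Qt^\Lambda\mathcal F$.
\item[(b)] If $\phi$ and $\psi$ are flat along $\cC$, then $\int_Qt^{-\Lambda}\mathcal E\leq C\int_Qt^{-\Lambda}\mathcal F$.
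\end{enumerate}
\end{lemma}

\begin{proof}
A change of connection only changes the constants, so we assume that the connections are metric. Put
\[
	T_{ab}:=\langle\n_a\phi,\n_b\phi\rangle-\tfrac12g_{ab}\big(\langle\n^c\phi,\n_c\phi\rangle+|\phi|^2\big),\qquad J:=-T(Z,\cdot)^\sharp+|\psi|^2Z.
\]
The vector field $J$ is future directed causal or zero, and $|\div J|\leq C_1(\mathcal E+\mathcal F)$. By Lemma \ref{le: time}, $Zt$ is negative and $\n t-c'tZ$ is future directed causal for some $c'>0$. Hence
\[
	-Jt=T(Z,\n t)-|\psi|^2Zt\geq c_1t\,\mathcal E
\]
for some $c_1>0$. If $c_1\Lambda\geq2C_1$ and $\Lambda\geq1$, it follows that
\[
	\div(t^\Lambda J)\leq C_1t^\Lambda(\mathcal F-\mathcal E),\qquad\div(t^{-\Lambda}J)\geq C_1t^{-\Lambda}(\mathcal E-\mathcal F).
\]
We integrate over $Q$. In case (a) the only boundary term is the outward flux through the future boundary, which is non-negative. In case (b) the field $t^{-\Lambda}J$ is smooth and flat along $\cC$, because $t\geq f$. The only boundary term is then the outward flux through $B$, which is non-positive.
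\end{proof}

\begin{lemma}\label{le: solve}
Let $\mathsf P$ be an operator on a tensor bundle which equals $\Box$ up to lower order terms. Let $e$ be a smooth section over $\{t<2t_0\}$, supported in $\{f\geq0\}$. Then there is exactly one $\phi\in C^\infty(Q)$ which is flat along $\cC$ and satisfies $\mathsf P\phi=e$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{le: energy}(b). On $\{f>0,\ t<2t_0\}$, both $f$ and $t$ decrease strictly along future directed causal curves. The causal diamonds in this set are thus relatively compact, and the set is globally hyperbolic. Let $e_\e:=\chi_0(f/\e)\,e$, where $\chi_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. The support of $e_\e$ is future compact. Hence $\mathsf P\phi_\e=e_\e$ has a solution supported in $\{f\geq\e\}$, see \cite{Baer}.

For each $k$ we apply Lemma \ref{le: energy}(b) to $(\phi_\e,\n\phi_\e,\dots,\n^k\phi_\e)$, with $\mathcal F=C\sum_{j\leq k}|\n^je_\e|^2$. Since $e$ is flat along $\cC$, we have $\mathcal F\leq C_lf^l\leq C_lt^l$ for all $l$, uniformly in $\e$. So $\phi_\e$ is bounded in every $H^k(Q)$, and a subsequence converges in $C^\infty(Q)$ to the required solution.
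\end{proof}

\subsection{The transport equations}

For $z\in\mathbb C\setminus\R$ let $f_+^z$ be the usual distribution, defined by analytic continuation in $z$. By \eqref{eq: eikonal}, every smooth symmetric tensor $a$ satisfies
\begin{align}
	\Box_L(f_+^za)&=2z\,f_+^{z-1}\,\mathsf D_za+f_+^z\,\Box_La,\qquad\mathsf D_z:=\n_L+\tfrac12\Box f-(z-1)\tilde\kappa,\label{eq: box f}\\
	\div(f_+^za)&=z\,f_+^{z-1}\,a(L,\cdot)+f_+^z\div a.\label{eq: div f}
\end{align}
The analogue of \eqref{eq: box f} holds for $\Box$ on one-forms. In particular, these wave operators lower the power of $f_+$ by only one.

Over $\cC_0:=\cC\cap\{t<2t_0\}$, let $F$ be the bundle of complex trace-free symmetric $2$-tensors $a$ with $a(L,\cdot)=0$. Since $L$ is tangent to $\cC$ and $\n_LL=-\tilde\kappa L$ there, $\mathsf D_z$ acts on sections of $F$. Let $\mathsf H$ be parallel transport once around $\gamma$, acting on $F_{\gamma(0)}$. Parallel transport around $\gamma$ multiplies $L$ by $\beta^{-1}$ and acts orthogonally on $L^\perp/L$. On the invariant subspace of symmetric products of $L$ with vectors in $L^\perp$, the eigenvalues of $\mathsf H$ thus have modulus $\beta^{-1}$ or $\beta^{-2}$. The quotient consists of the trace-free symmetric tensors on $L^\perp/L$. It is non-zero because $n\geq3$, and $\mathsf H$ acts unitarily on it. Consequently $\mathsf H^{-1}$ has spectral radius $1$, and there is $a^0\in F_{\gamma(0)}$ with
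\[
	\mathsf Ha^0=\nu a^0,\qquad|\nu|=1,\qquad a^0|_{\ker df}\neq0.
\]
Let $z_k=z_0+2\pi ik/\kappa$, $k\in\N_0$, be the solutions with positive imaginary part of
\begin{equation}\label{eq: quantisation}
	\exp\int_0^1\big(\tfrac12\Box f(\gamma(v))-(z-1)\kappa\big)\,dv=\nu.
\end{equation}

\begin{lemma}\label{le: transport}
Let $z$ be one of the $z_k$. For each integer $j\geq1$, the operator $\mathsf D_{z+j}$ is surjective on the smooth sections of $F$. The equation $\mathsf D_za=0$ has a smooth solution in $F$ with $a(\gamma(0))=a^0$.
\end{lemma}

\begin{proof}
All forward orbits of $L$ in $\cC_0$ converge to $\gamma$, so it suffices to solve the equations near $\gamma$. Trivialise $F$ over $\cC\cap\Gamma$, and let $R=R_0$ be the return map. Integration from one intersection with $\Gamma$ to the next turns $\mathsf D_{z+j}b=c$ into the equivalent equation
\[
	b=G\cdot(b\circ R)+c'
\]
on $\cC\cap\Gamma$. Here $G$ and $c'$ are smooth, and $G(0)=\beta^j\nu\,\mathsf H^{-1}$ by \eqref{eq: quantisation}. The iterates $R^l$ tend to $0$ exponentially in every $C^i$. The products $G_l:=G\cdot(G\circ R)\cdots(G\circ R^{l-1})$ therefore satisfy $\|G_l\|_{C^i}\leq C_{i,\e}(\beta^j+\e)^l$ for all $\e>0$. For $j\geq1$ the series $b:=\sum_{l\geq0}G_l\cdot(c'\circ R^l)$ converges in $C^\infty$ and solves the equation.

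For $j=0$ the series still converges if $c$ vanishes on $\gamma$, since then $\|c'\circ R^l\|_{C^i}\leq C_i\sigma^l$. In this case $b(0)=0$. As $G(0)a^0=a^0$, there is a section $\tilde a$ with $\tilde a(\gamma(0))=a^0$ and $\mathsf D_z\tilde a=0$ on $\gamma$. We take $c:=\mathsf D_z\tilde a$ and $a:=\tilde a-b$.
\end{proof}

\subsection{Finishing the proof}

We use the identities
\begin{equation}\label{eq: commute}
	\div\circ\,\Box_L=\Box\circ\div,\qquad\tr\circ\,\Box_L=\Box\circ\tr,
\end{equation}
which hold on any Ricci-flat manifold.

\begin{proof}[Proof of Theorem \ref{thm: waves}]
It remains to construct the $w_k$. Let $z=z_k$. We find, by induction on $j\geq0$, smooth trace-free tensors $a^{(j)}$ such that $w^{(j)}:=f_+^za^{(j)}$ satisfies
\begin{equation}\label{eq: induction}
	\Box_Lw^{(j)}\in f_+^{z+j}C^\infty,\qquad\div w^{(j)}\in f_+^{z+j}C^\infty.
\end{equation}
For $j=0$ we take a trace-free extension of the solution of $\mathsf D_za=0$ from Lemma \ref{le: transport}, and use \eqref{eq: box f} and \eqref{eq: div f}.

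Assume \eqref{eq: induction}. The map $b\mapsto b(L,\cdot)$ from trace-free symmetric tensors to one-forms is onto. By \eqref{eq: div f} we can thus choose a trace-free $b$ such that $w':=w^{(j)}+f_+^{z+j+1}b$ has $\div w'\in f_+^{z+j+1}C^\infty$. We still have $\Box_Lw'=f_+^{z+j}c$ with $c$ smooth and trace-free. By \eqref{eq: commute},
\[
	\div(f_+^{z+j}c)=\Box\div w'\in f_+^{z+j}C^\infty.
\]
Hence $c(L,\cdot)=0$ on $\cC_0$, that is, $c|_{\cC_0}$ is a section of $F$. By Lemma \ref{le: transport} there is a section $b'$ of $F$ with $2(z+j+1)\mathsf D_{z+j+1}b'=-c$ on $\cC_0$. We extend it as a trace-free tensor. Then $a^{(j+1)}:=a^{(j)}+f^{j+1}(b+b')$ satisfies \eqref{eq: induction} with $j+1$ in place of $j$.

By Borel's lemma there is a smooth trace-free $a$ on $\{t<2t_0\}$ with $a-a^{(j)}=O(f^{j+1})$ for all $j$. Then $\Box_L(f_+^za)$ and $\div(f_+^za)$ are smooth and supported in $\{f\geq0\}$. Lemma \ref{le: solve} gives $\phi$, flat along $\cC$ and extended by zero, such that $w_k:=f_+^za+\phi$ solves $\Box_Lw_k=0$ on $\{t<t_0\}$. Both $\div w_k$ and $\tr w_k$ are smooth on $Q$ and flat along $\cC$. By \eqref{eq: commute} and the uniqueness in Lemma \ref{le: solve}, they vanish. Finally, $a_k:=a+f_+^{-z}\phi$ is smooth and $a_k(\gamma(0))=a^0$.
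\end{proof}

\section{Non-genericity of closed causal curves}\label{sec: generic}

Let $U$ be the union of the forward integral curves of $Z$ which start on $\S$. Since $\S$ is acausal, the flow identifies $U$ with an open subset of $[0,\infty)\times\S$, and $Z=\d_s$. We have $U\cap D=J^+(\S)$, and $Q\subset U\setminus\S$ by Lemma \ref{le: time}. The set
\[
	Q':=Q\cap\{t\geq t_0/3\}
\]
is a compact subset of $D$, and so is $J^-(Q')\cap U$. We fix a compact neighbourhood $\cK_0\subset D$ of the latter set in $U$, and put
\[
	\cK:=\cK_0\cup Q,\qquad Q'':=\big(Q\cap\{f>0\}\big)\setminus J^-(Q').
\]
The set $Q''$ is open and contains all points close to $\gamma$ at which $f>0$.

\subsection{The functionals on the initial data}

For a symmetric $2$-tensor $u$, let $\dot d(u)$ and $\Ric'(u)$ be the first variations in the direction $u$ of the data induced on $\S$ and of the Ricci tensor. Recall that
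\begin{equation}\label{eq: lin Ric}
	2\,\Ric'(u)=-\Box_Lu+\L_{(\div\bar u)^\sharp}\,g,\qquad\bar u:=u-\tfrac12(\tr u)\,g.
\end{equation}

\begin{lemma}\label{le: functionals}
There are an integer $p$ and distributions $\ell_k$ on $\S$, of order at most $p$ and supported in $J^-(Q')\cap\S$, such that
\begin{equation}\label{eq: bound}
	|\ell_k(\dot d(u))|\leq C_k\|\Ric'(u)\|_{C^p(\cK)}
\end{equation}
for all smooth $u$ defined near $\cK$ in $U$. If $\Ric'(u)$ has compact support in $Q''$, then
\begin{equation}\label{eq: pairing}
	\ell_k(\dot d(u))=\int g\big(\Ric'(u),w_k\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi=\chi(t)$ equal $1$ for $t\leq t_0/3$ and $0$ for $t\geq2t_0/3$. The distributions $\Box_L(\chi w_k)$ and $\div(\chi w_k)$ are supported in $Q'$. Let $w_k^-$ be the solution on $D$ of $\Box_Lw_k^-=-\Box_L(\chi w_k)$ with support in $J^-(Q')$, see \cite{Baer}. We extend it by zero to the open set $D\cup U$ and put
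\[
	W_k:=\chi w_k+w_k^-.
\]
Then $\Box_LW_k=0$, and $W_k=w_k$ on $Q''$. The divergence of $W_k$ solves a homogeneous wave equation and is supported in $J^-(Q')$, so it vanishes. By \eqref{eq: lin Ric}, $W_k$ lies in the kernel of the formal adjoint of $\Ric'$.

Since $W_k$ solves a wave equation, near $\S$ it is a smooth function of time with values in the distributions on $\S$. Its product with the characteristic function of $U$ is therefore defined, and has compact support. We set
\[
	I_k(u):=\int_Ug\big(\Ric'(u),W_k\big).
\]
The real part of $z_k$ is independent of $k$, so all $W_k$ lie in the same local Sobolev space. The pairing with $\chi w_k$ involves only derivatives on $Q$, as one sees by integrating by parts in $f$. Hence $|I_k(u)|\leq C_k\|\Ric'(u)\|_{C^p(\cK)}$ with $p$ independent of $k$.

By Green's formula, $I_k(u)$ is a distribution applied to the $1$-jet of $u$ along $\S$. Moreover $I_k(\L_Yg)=0$ for all $Y$. By adding $\L_Yg$ with $Y|_\S=0$, which does not change $\dot d(u)$, we can make the normal components of $u$ in Gaussian coordinates vanish to second order on $\S$. The remaining part of the $1$-jet is equivalent to $\dot d(u)$. So $I_k(u)=\ell_k(\dot d(u))$ for a distribution $\ell_k$ with the stated support, and we increase $p$ to bound its order.
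\end{proof}

\begin{lemma}\label{le: independent}
The $\ell_k$ span an infinite dimensional space of functionals on the smooth compactly supported solutions of the linearised constraint equations.
\end{lemma}

\begin{proof}
Fix $l\in\N$. Suppose that $\sum_{k\leq l}c_k\ell_k$ vanishes on all such solutions, and put $w:=\sum_{k\leq l}c_kw_k$. We show that the vectors $c\in\mathbb C^{l+1}$ with this property form a space of dimension at most $(n+1)(n+2)$. As $l$ is arbitrary, this proves the lemma.

Let $T$ be a smooth divergence-free symmetric tensor with compact support in $Q''$. Define $u$ on $D$ by $\Box_L\bar u=-2T$ and $\supp u\subset J^-(\supp T)$. By \eqref{eq: commute} we have $\div\bar u=0$, so $\Ric'(u)=T-\frac1{n-1}(\tr T)g$. This vanishes near $\S$. Thus $\dot d(u)$ is a compactly supported solution of the linearised constraints. Since $w$ is trace-free, \eqref{eq: pairing} gives
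\begin{equation}\label{eq: annihilate}
	\int g(T,w)=0.
\end{equation}

Put $\mathcal R:=(\Rm,\n\Rm,\dots,\n^l\Rm)$, where $\Rm$ is the curvature tensor, and let $\mathcal R'$ be its linearisation. Choose vector fields $X,Y\in\ker df$ with $a^0(X,Y)\neq0$ at $\gamma(0)$. As a point of $Q''$ tends to $\gamma(0)$, the most singular term of $(\n^j\Rm)'(w_k)$ is the one in which all $j+2$ derivatives fall on $f^{z_k}$. Therefore
\[
	f^{j+2-z_k}\,(\n^j\Rm)'(w_k)(Z,\dots,Z;X,Z,Z,Y)\longrightarrow\pm\tfrac12(Zf)^{j+2}a^0(X,Y)\,z_k(z_k-1)\cdots(z_k-j-1),
\]
with a sign depending only on conventions. For $0\leq j,k\leq l$, the determinant of the limit is a non-zero multiple of a Vandermonde determinant. Hence $\mathcal R'(w_0),\dots,\mathcal R'(w_l)$ are pointwise linearly independent on a non-empty open subset of $Q''$.

For a vector field $\xi$ we have $\mathcal R'(\L_\xi g)=\L_\xi\mathcal R$, and the value of this tensor at a point depends only on the $1$-jet of $\xi$ there. These values form the image $\mathcal G$ of a bundle map of rank at most $(n+1)(n+2)$. On a smaller open set the rank is constant, so that $\mathcal G$ is a subbundle. Let $\varphi$ be a section of its annihilator with compact support in this set. Then $T:=(\mathcal R')^*\varphi$ is orthogonal to all $\L_\xi g$, so it is divergence-free. By \eqref{eq: annihilate}, $\mathcal R'(w)$ is annihilated by every such $\varphi$. Thus $\sum c_k\mathcal R'(w_k)$ lies in $\mathcal G\otimes\mathbb C$, and the bound on the dimension follows.
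\end{proof}

\subsection{Data with bounded geometry}

Let $\cV:=\R\oplus T\S$. We fix a positive definite metric on $\cV$ and a compatible connection $\mathring\n$. In any spacetime $M'$ containing data on $\S$, the future unit normal identifies $TM'|_\S$ with $\cV$. Let $\mathcal X$ be the space of continuous maps $\xi:[0,1]\to\cV$ which take values in a single fibre, with the compact-open topology. For $\xi\in\mathcal X$, let $c_\xi$ be the curve in $M'$ which starts at the base point of $\xi$ and whose velocity at time $\tau$ is the parallel transport of $\xi(\tau)$ along the curve.

Choose a countable basis of $\mathcal X$ which is closed under finite unions.

\begin{definition}
Let $O$ be an element of this basis and let $A=(A_0,\dots,A_m)\in\N^{m+1}$. We denote by $\cB(O,A)$ the set of data contained in some vacuum spacetime in which the following holds for all $\xi\in O$. The curve $c_\xi$ exists on $[0,1]$, and for $j\leq m$ the parallel transport of $\n^j\Rm$ from $c_\xi(1)$ to $c_\xi(0)$ has norm at most $A_j$.
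\end{definition}

These countably many sets are the $\cB_i$ of Theorem \ref{thm: codim}.

We return to the spacetime $M$. Let $\cK_1$ be the intersection of $U$ with the causal past of a compact neighbourhood of $\cK_0$ in $D$. Choose a compact neighbourhood $U_0$ of $\cK_1\cup Q$ in $U$ which contains $[0,s]\times\{x\}$ whenever it contains $(s,x)$. Let $\Omega\subset\S$ be a compact neighbourhood of $U_0\cap\S$.

We pull $\cV$ and $\mathring\n$ back to $U$. Parallel transport along $Z$ identifies $TU$ with $\cV$, and $Z$ with a section $\zeta$ of $\cV$. The point $(s,x)$ is the endpoint of $c_\xi$ for $\xi=\xi_{s,x}$, where
\[
	\xi_{s,x}(\tau):=s\,\zeta(\tau s,x).
\]
The $\xi_{s,x}$ with $(s,x)\in U_0$ form a compact subset of $\mathcal X$. By continuous dependence for ordinary differential equations, this set is contained in a basis element $O$ on which the curves $c_\xi$ exist in $M$ and stay, together with their parallel transports, in a compact set. There is thus an infinite sequence $A_0,A_1,\dots$ with
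\[
	d\in\cB^m:=\cB\big(O,(A_0,\dots,A_m)\big)\qquad\text{for every } m.
\]

\subsection{The key lemma}

\begin{lemma}\label{le: key}
There are $m$ and $C$ with the following property. If $d'\in\cB^m$ and $\e:=\|d'-d\|_{C^{m+1}(\Omega)}$ is sufficiently small, then there is a Ricci-flat Lorentzian metric $\hat g$ on a neighbourhood of $\cK$ in $U$ which induces the data $d'$ and satisfies
\[
	\|\hat g-g\|_{C^{p+2}(\cK)}\leq C\e^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $m\geq2$, and let $(M',g')$ be a spacetime for $d'=(\bar g',K')$ as in the definition of $\cB^m$. Define the smooth map $\Psi:U_0\to M'$ by $\Psi(s,x):=c_{\xi_{s,x}}(1)$, and put $\hat g:=\Psi^*g'$. Wherever $\hat g$ is non-degenerate, it is Ricci-flat and induces $d'$.

\emph{Step 1: A priori bounds.} Identify $\Psi^*TM'$ with $\cV$ by parallel transport along the $s$-lines. Then $d\Psi$ is a $\cV$-valued one-form $\vartheta'$ with $\vartheta'(\d_s)=\zeta$. The connection is $\mathring\n+\omega'$ with $\omega'(\d_s)=0$. The fibre metric is $\eta'=-1\oplus\bar g'$, which is independent of $s$, and $\hat g=\eta'(\vartheta',\vartheta')$. Let $\sR'_j$ be the pull-back of $\n^j\Rm$. For vector fields $X$ which commute with $\d_s$, the structure equations give
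\begin{equation}\label{eq: structure}
	\d_s\vartheta'(X)=\mathring\n_X\zeta+\omega'(X)\zeta,\qquad\d_s\omega'(X)=\sR'_0\big(\zeta,\vartheta'(X)\big).
\end{equation}
By definition we also have
\begin{equation}\label{eq: higher}
	\mathring\n_X\sR'_j=\sR'_{j+1}\big(\vartheta'(X),\dots\big)-\omega'(X)\cdot\sR'_j.
\end{equation}
At $s=0$, the quantities $\vartheta'$ and $\omega'$ are determined by the $1$-jet of $d'$. We know that $|\sR'_j|\leq A_j$ on $U_0$. Induction on $i$ in \eqref{eq: structure} and \eqref{eq: higher} shows that $(\vartheta',\omega',\sR_0')$ is bounded in $C^i(U_0)$ for $i\leq m$, by a constant which involves only $A_0,\dots,A_i$ and not $d'$. In particular, $u:=\hat g-g$ satisfies
\begin{equation}\label{eq: high norm}
	\|u\|_{C^m(U_0)}\leq C_m.
\end{equation}

\emph{Step 2: A weighted estimate.} Let $\vartheta,\omega,\eta,\sR_0$ be the same quantities for $M$, where $\Psi$ is the identity. Put $\phi:=\sR_0'-\sR_0$, and let $\psi$ be the $1$-jet of $(\vartheta'-\vartheta,\omega'-\omega,\eta'-\eta)$. We claim that
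\begin{equation}\label{eq: system}
	|\Box\phi|^2+|\n_Z\psi|^2\leq C_0\,\mathcal E,\qquad\mathcal E=|\phi|^2+|\n\phi|^2+|\psi|^2,
\end{equation}
on $U_0$. Here $\Box$ and $\n$ are defined by $g$ and $\mathring\n$, and $C_0$ depends on $A_0,A_1,A_2$ but \emph{not on $m$}.

The estimate for $\n_Z\psi$ follows from \eqref{eq: structure} and its first derivatives. Fix a small $c>0$. Where $|\vartheta'-\vartheta|<c$, the map $\Psi$ is a local diffeomorphism. There the vacuum equation $\Box\Rm=\Rm*\Rm$ on $M'$ takes the form
\[
	\hat g^{ab}\n_a\n_b\sR_0'=\mathcal N\big(j^1\vartheta',j^1\omega',j^1\eta',j^1\sR_0'\big)
\]
with a smooth function $\mathcal N$ of the $1$-jets. We subtract the same equation for $M$ and use the $C^2$ bound from Step 1. This gives the estimate for $\Box\phi$. Where $|\vartheta'-\vartheta|\geq c$, the estimate holds because $\Box\phi$ is bounded and $\mathcal E\geq c^2$. This proves \eqref{eq: system}.

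In a vacuum spacetime, $\Rm$ and $\n\Rm$ along $\S$ are smooth functions of the $3$-jet of the data, by the Gauss, Codazzi and Bianchi equations. Hence $\mathcal E\leq C\e^2$ on $U_0\cap\S$. The standard energy estimate for \eqref{eq: system} in the globally hyperbolic spacetime $D$ gives
\begin{equation}\label{eq: L2 far}
	\int_{\cK_1}\mathcal E\leq C\e^2.
\end{equation}
Now apply Lemma \ref{le: energy}(a) to $\chi\phi$ and $\chi\psi$, with $\chi$ as in the proof of Lemma \ref{le: functionals}. The terms containing derivatives of $\chi$ are supported in $Q'\subset\cK_1$, so they are controlled by \eqref{eq: L2 far}. Since $|u|\leq C|\psi|$, we obtain
\begin{equation}\label{eq: L2}
	\int_{\cK_1}|u|^2+\int_Qt^\Lambda|u|^2\leq C\e^2,
\end{equation}
where $\Lambda$ is independent of $m$.

\emph{Step 3: Interpolation.} Put $a:=(\Lambda+n+1)/2$. For $x\in\cK$ and small $\tau>0$, there is a coordinate ball of radius $c\tau$, within distance $\tau$ of $x$, which lies either in $\cK_1$ or in $Q\cap\{f\geq c\tau\}$. Here $c>0$ is independent of $x$ and $\tau$. Since $t\geq f$, \eqref{eq: L2} shows that the root mean square of $u$ on this ball is at most $C\e\tau^{-a}$. By \eqref{eq: high norm}, $u$ differs on the ball by $O(\tau^m)$ from its Taylor polynomial of degree $m-1$ at $x$. All norms on polynomials of this degree are equivalent, so rescaling gives
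\[
	|\n^ju(x)|\leq C_m\tau^{-j}\big(\e\tau^{-a}+\tau^m\big),\qquad j<m.
\]
With $\tau=\e^{1/(m+a)}$ the right hand side is $O(\e^{(m-j)/(m+a)})$. As $a$ does not depend on $m$, we can fix $m$ such that $(m-p-2)/(m+a)\geq3/4$. This proves the estimate. For small $\e$ it also shows that $\hat g$ is Lorentzian near $\cK$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm: codim}]
Part (a) is Lemma \ref{le: independent}. For (b) we take the set $\cB^m$ and the norm $C^{m+1}(\Omega)$ from Lemma \ref{le: key}. Let $d'$, $\e$ and $\hat g$ be as in that lemma, and put $u:=\hat g-g$. Both metrics are Ricci-flat, so
\[
	\|\Ric'(u)\|_{C^p(\cK)}\leq C\|u\|^2_{C^{p+2}(\cK)}\leq C\e^{3/2}.
\]
For the same reason, $d'-d-\dot d(u)$ is $O(\e^{3/2})$ in $C^p(\cK\cap\S)$, since it is the quadratic remainder in the expansion of the induced data. Lemma \ref{le: functionals} now gives $|\ell_k(d'-d)|\leq C_k\e^{3/2}$.
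\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\mathcal A_i$ be the closure of $\cB_i\cap\cD$ in $\cD$. The boundary of a closed set is nowhere dense. It therefore suffices to show that every $d\in\cD$ which creates a closed causal curve lies in some $\d\mathcal A_i$.

Take $i$ as in Theorem \ref{thm: codim}, so that $d\in\mathcal A_i$. By continuity, estimate (b) holds for all $d'\in\mathcal A_i$ close to $d$. By (a) there are $k$ and a smooth compactly supported solution $\dot d$ of the linearised constraints with $\ell_k(\dot d)\neq0$. Lemma \ref{le: stability} gives $\e_j\to0$ and $d_j\in\cD$ with $d_j\to d$ and $(d_j-d)/\e_j\to\dot d$. If $d_j\in\mathcal A_i$ for infinitely many $j$, then (b) implies $\ell_k(\dot d)=0$. So $d_j\notin\mathcal A_i$ for large $j$, and $d\in\d\mathcal A_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Ori}]
The space $\cD$ is a $G_\delta$ subset of an affine Fr\'echet space, so the complement of a meagre set is dense in $\cD$. The cores of \cite{Ori05,Ori07} are vacuum data on compact solid tori, and belong to case (ii).
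\end{proof}

\section*{Appendix}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\setcounter{lemma}{0}

The first lemma is the classical linearisation stability theorem. We recall the argument in the form needed above.

\begin{lemma}\label{le: stability}
Let $d\in\cD$, and let $\dot d$ be a smooth compactly supported solution of the linearised constraint equations at $d$. Then there are $\e_j\to0$ and $d_j\in\cD$ such that $(d_j-d)/\e_j\to\dot d$ in all the seminorms defining the topology of $\cD$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the constraint map and $\Phi'$ its linearisation at $d$. In case (ii) we extend $d$, without imposing the constraints, to the double of $\overline\S$. Put
\[
	\mathsf E(\varphi,X):=\big(\varphi\,\bar g,\ \L_X\bar g-\tfrac2n(\div X)\,\bar g\big).
\]
The operator $\Phi'\circ\mathsf E$ is elliptic. It is Fredholm between H\"older spaces, which are weighted in case (i). An element of its cokernel which annihilates $\Phi'(C_c^\infty)$ lies in the kernel of $(\Phi')^*$. In case (iii) this kernel is trivial \cite{FiMa,Moncrief}. In case (i) the element decays at infinity and hence vanishes, see \cite[Prop.~3.1]{CS} and \cite[Lemma 20]{EHLS}. In case (ii) it vanishes as soon as it vanishes outside $\overline\S$ \cite[Prop.~2.1]{CH}. Consequently
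\[
	(\varphi,X,e,e')\mapsto\Phi'\big(\mathsf E(\varphi,X)+e\big)-e'
\]
is onto, with finite dimensional kernel, if $e$ and $e'$ range over suitable finite dimensional spaces of smooth compactly supported sections. Here $e'=0$ in cases (i) and (iii), and $e'$ is supported outside $\overline\S$ in case (ii).

For each $j$ and small $\e$, the implicit function theorem now solves
\[
	\Phi\big(d+\e\dot d+\mathsf E(\varphi,X)+e\big)=\Phi(d)+e'
\]
with $\mathsf E(\varphi,X)+e=O(\e^2)$ in the first $j$ seminorms. By elliptic regularity the resulting data lie in $\cD$. It remains to choose $\e=\e_j$ sufficiently small.
\end{proof}

Next we verify \eqref{eq: create} in the examples. We use that a past directed timelike curve cannot leave a set $\{F\geq0\}$ on whose boundary $\n F$ is non-zero, causal and future directed.

\begin{lemma}
Let $g$ be the metric \eqref{eq: Ori} on $\{|x|<x_0\}$, and assume that $|H|\leq h|x|^2$ with $h<\kappa^2/4$. Then $\gamma=\{x=0,\ y=0\}$ is created by a spacelike solid torus.
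\end{lemma}

\begin{proof}
For $F_a:=y-a\kappa|x|^2/2$ we compute
\[
	g(\n F_a,\n F_a)=-2\kappa F_a-a(1-a)\kappa^2|x|^2-H.
\]
Choose $a_1<a_2<a_3$ with $a_i(1-a_i)\kappa^2>h$, and write $F_i$ for $F_{a_i}$. Then $\n F_i$ is timelike on $\{F_i\geq0\}\setminus\gamma$. We orient time so that it is future directed. For small $c>0$, the hypersurface $\S:=\{F_1=c,\ F_2>0\}$ is spacelike and acausal.

The closure of the past of $\gamma$ lies in $\{F_3\geq0\}$. Consider a point of this set with $F_1<c$ which is not on $\gamma$. Both $F_1$ and $F_2$ are positive there, and they increase along any past directed causal curve from this point. Until it meets $\S$, such a curve stays in a compact set on which $\n F_1$ is timelike. If it is past inextendible, it must therefore meet $\S$. So the point lies in $D(\S)$.
\end{proof}

\begin{lemma}
Let $\gamma$ be a future incomplete closed generator of the future Cauchy horizon $\mathcal H$ of $\S$. If $\mathcal H$ is smooth and totally geodesic near $\gamma$, with $D(\S)$ on its past side, then $\gamma$ is created by $\S$.
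\end{lemma}

\begin{proof}
Parametrise $\gamma$ as in \eqref{eq: kappa}, so that $\kappa>0$. Let $y$ be a defining function of $\mathcal H$ near $\gamma$ with $\n y=\dot\gamma$ on $\gamma$. Then $\{y>0\}\subset D(\S)$, and $g(\n y,\n y)=-2\tilde\kappa y$ with $\tilde\kappa=\kappa$ on $\gamma$. The degenerate metric of $\mathcal H$ is invariant along the generators. So is the squared distance $r$ from $\gamma$ which it defines, and $r$ is smooth near $\gamma$. Extend $r$ to a function which is constant along the integral curves of a transverse vector field. Then $g(\n y,\n r)=O(y)$ and $|dr|^2=O(r)$. For $F:=y-\delta r$ with small $\delta>0$, we get
\[
	g(\n F,\n F)\leq-\kappa y+C\delta y\leq0
\]
on $\{F\geq0\}$ near $\gamma$. The closure of the local past of $\gamma$ thus lies in $\{y\geq\delta r\}\subset D(\S)\cup\gamma$.
\end{proof}

\end{document}
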